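\documentclass{article}
\usepackage{amsmath,amssymb,mathrsfs}

\def\a{{\mathfrak a}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\bG{{\bf G}}
\def\bC{{\bf C}}
\def\bL{{\bf L}}
\def\bP{{\bf P}}
\def\bT{{\bf T}}
\def\bU{{\bf U}}
\def\CB{{\mathscr B}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\bs{\backslash}
\def\de{\delta}
\def\ep{\varepsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\la{\lambda}
\def\La{\Lambda}
\def\si{\sigma}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\PSL{{\rm PSL}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
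\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A prime geodesic theorem without weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\newpage
\section*{Introduction}

On a locally symmetric space of rank one and finite volume, the prime geodesic theorem (PGT) says that there are about $x/\log x$ closed geodesics of norm at most $x$ \cite{Huber,Margulis69,GW}. In higher rank the known asymptotics are of a different kind. Either each geodesic is weighted by the volume of the flat containing it \cite{D1,DGS,DL}, or only the geodesics of a prescribed singular type are counted \cite{D2,DH,DP}. The weights are regulators, so to remove them one has to separate class numbers from regulators. For the plain number of free homotopy classes only bounds seem to be known, see \cite{Knieper} and \cite{DL}, Theorem 1.6.

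In this paper every class is counted, and each is counted once. Let $\Ga$ be an irreducible lattice, cocompact or not, in a connected semisimple Lie group $G$ of higher rank, with trivial centre and no compact factors. The \emph{norm} $N(\ga)$ is the product of the absolute values of those eigenvalues of $\Ad(\ga)$ which lie outside the unit circle. It is the unstable Jacobian of the closed geodesic, and in rank one it is the usual norm. Let $\pi(x)$ be the number of semisimple conjugacy classes in $\Ga$ with $1<N(\ga)\le x$. We prove in Theorem \ref{thm:PGT} that
$$
\pi(x)=c_G\li(x)+O\left(\frac{x}{(\log x)^{1+\kappa}}\right)
$$
for some $\kappa>0$. The constant $c_G$ is explicit. It is positive exactly when $\rank G-\rank K\le1$, where $K$ is a maximal compact subgroup.

The main term comes entirely from singular geodesics. For compact quotients of $\SL_4(\R)$, Deitmar and Pavey \cite{DP} counted the geodesics belonging to one Cartan subgroup and found the main term $2\li(x)$. Their norm agrees with ours, and the theorem shows that their geodesics make up almost all closed geodesics. It also follows that the Ruelle product over all primitive classes vanishes to order $c_G$ at $s=1$. For $\SL_d(\Z)$ we obtain a statement about unweighted sums of class numbers, of the type proved by Sarnak \cite{Sarnak} in degree two, with no restriction on the signature.

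The difficulty can be described as follows. The classes belonging to a Cartan subgroup of split rank $r$ have total weight of order $x(\log x)^{r-1}$, and the elementary lower bound for a typical weight is $(\log x)^r$. This gives $O(x/\log x)$ classes for every $r$, which is the size of the main term. For $r\ge2$ we therefore have to show that the regulators are almost always larger than the elementary bound. That is, a typical $\ga$ should commute with nothing of polynomial size apart from its own powers.

In Section \ref{ch:points} we count lattice points, and use the result to discard degenerate classes and classes which travel far into a cusp. The counting follows the spectral method of \cite{DRS,GN}.

Section \ref{ch:cent} contains the theorem on centralisers. The closest earlier result is that of Diao \cite{Diao}, who showed that the fundamental solution of Pell's equation is superpolynomial for almost all discriminants. He uses Heath-Brown's approximate determinant method \cite{HB} to interpolate the small solutions in a short interval by a rational function, and we take this idea from him. A cocompact lattice contains no arithmetic progressions, so we interpolate on the group itself. In place of Diao's square sieve we interpolate at two scales and compare the poles.

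In Section \ref{ch:PGT} we compute the contribution of split rank one and prove the PGT. The test functions are built from the conjugation map, as in \cite{D1,DP}. They are evaluated by mixing, so the unitary dual is not needed.

The method has two limitations. When $c_G=0$ it gives only an upper bound. It also depends on the ordering by $N(\ga)$, for which all directions in the Weyl chamber have the same exponential weight. For the Riemannian length the exponential growth rate of the unweighted count remains open.

\newpage
\section{Lattice Points and Conjugacy Classes}
\label{ch:points}

The letters $C$ and $\de$ denote positive constants which depend only on $\Ga$ and may change from line to line. The same holds for implied constants. Constants with a subscript keep their values.

\subsection{Norms and heights}

Let $G$ be a connected semisimple Lie group of real rank at least two, with trivial centre and no compact factors. Let $\Ga\subset G$ be an irreducible lattice. By the arithmeticity theorem \cite{Margulis91} there is a $\Q$-simple adjoint group $\bG$ with $\bG(\R)^0=G\times G_c$ and $G_c$ compact, such that $\Ga$ is the projection of an arithmetic subgroup of $\bG(\Q)\cap\bG(\R)^0$. The Galois group permutes the absolutely simple factors of $\bG$ transitively, so $\bG(\Q)$ injects into each of them. We identify $\Ga$ with the arithmetic subgroup. It is Zariski dense.

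Let $\g$ be the Lie algebra of $\bG$, let $n=\dim\bG$, and fix a $\Ga$-stable lattice $\La\subset\g_\Q$ with a basis. The adjoint representation gives $\bG\subset\SL_n$ and $\Ga\subset\SL_n(\Z)$. When an element of $\Ga$ is compared with elements or subsets of $G$, its projection is meant. Let $\Ga_1\supset\Ga$ be the stabiliser of $\La$ in $\bG(\Q)\cap\bG(\R)^0$, and let $\Ga_1(p)$ be the kernel of reduction modulo the prime $p$.

Fix a Cartan involution of $G$, with fixed group $K$ and $(-1)$-eigenspace $\p$. With the Killing form it defines an inner product on $\g_\R$ invariant under $K\times G_c$. The operator norm satisfies $\|g^{-1}\|=\|g\|$ on $G\times G_c$ and depends only on the $G$-component. Put
$$
N(g)=\prod_\mu\max(1,|\mu|),
$$
where $\mu$ runs through the eigenvalues of $\Ad(g)$, and write $N(Z)=N(\exp Z)$ for $Z\in\p$. On an abelian subspace of $\p$ the function $\log N$ is a polyhedral norm, and $\|\exp Z\|\le N(Z)\le\|\exp Z\|^n$. For $R\ge1$ let
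$$
B(R)=\{g\in G:\|g\|\le R\},\qquad B(Z,R)=B(R)\exp(Z)B(R).
$$
The $KAK$ integration formula gives $\vol B(Z,R)\ll R^CN(Z)$.

We fix representatives $H=TA$ of the finitely many conjugacy classes of Cartan subgroups of $G$, with $T\subset K$ and $A=\exp\a$, $\a\subset\p$. They are abelian. The group $T$ has measure one. If $\dim A=1$, the measure on $A$ is the length $\log N$. In each $\a$ we fix a lattice of \emph{grid points} which comes within distance $1$ of every point.

On $\Ga\bs G$ we define
$$
\hgt(g)=\min_{\ga\in\Ga}\|\ga g\|,\qquad m(g)=\#\{\ga\in\Ga_1:\|g^{-1}\ga g\|\le4\}.
$$
The height is continuous and right $K$-invariant.

\begin{lemma}
\label{lem:height}
For $g\in G$ and $Y\ge1$ we have

a) $\hgt(g)^{-1}\asymp\min\{\|g^{-1}X\|:0\ne X\in\La\}$;

b) $\vol\{\hgt>Y\}\ll Y^{-\de}$;

c) $\int_{\hgt\le Y}m(y)\,dy\ll(\log 2Y)^C$.
\end{lemma}
\prf
By reduction theory \cite{Borel} we can write $g=\ga fab$. Here $\ga\in\Ga$, $f$ lies in a fixed finite subset of $\bG(\Q)$, $b$ lies in a fixed compact set, and $a$ lies in the closed positive chamber of a maximal $\Q$-split torus. Thus $\hgt(g)\ll\|a\|$. Let $X$ run through a fixed rational eigenbasis for this torus. A bounded multiple of $\ga fX$ lies in $\La$, and $\|g^{-1}\ga fX\|\ll\|a\|^{-1}$ for one of these $X$. Conversely $\|g^{-1}X\|\gg\hgt(g)^{-1}$ for all non-zero $X\in\La$. Hence both sides of a) are $\asymp\|a\|^{-1}$.

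Part b) follows from the exponential decay of the Haar density on a Siegel set. The set $\{\hgt\le Y\}$ is covered by $\ll(\log2Y)^C$ sets $\Ga gB(C)$. For $y\in gB(C)$ we have $m(y)\le\#\{\ga\in\Ga_1:\ga y\in gB(4C)\}$. The integral of the right hand side over $\Ga\bs G$ is a constant, which gives c).
\qed

\subsection{Counting lattice points}

We use two known forms of the estimate
\begin{equation}
\label{eqn:mixing}
\int_{\Ga'\bs G}F_1(gb)F_2(g)\,dg=\frac{\int F_1\int F_2}{\vol(\Ga'\bs G)}+O\left(\|b\|^{-\de}\,\|F_1\|\,\|F_2\|\right).
\end{equation}
It holds for $\Ga'=\Ga$ and $F_i\in C_c^\infty(\Ga\bs G)$, with $L^2$-Sobolev norms of a fixed order. This is the strong spectral gap for irreducible lattices \cite{KS}. It also holds for $\Ga'=\Ga_1$ and $\Ga'=\Ga_1(p)$ and right $K$-invariant $F_i$, with $L^2$-norms and with constants independent of $p$. This is property $(\tau)$ \cite{BS,Clozel}. For the passage from spectral gaps to matrix coefficients see \cite{CHH}.

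\begin{lemma}
\label{lem:count}
Let $\Ga'$ be $\Ga_1$ or $\Ga_1(p)$, let $\ga_0\in\Ga_1$ and $y\in G$. The number of $\ga\in\Ga'\ga_0$ with $y^{-1}\ga y\in B(Z,R)$ is
$$
\ll R^CN(Z)\left([\Ga_1:\Ga']^{-1}+m(y)N(Z)^{-\de}\right).
$$
\end{lemma}
\prf
Let $F_y(g)=\#\{\ga\in\Ga':\ga g\in yB(2)\}$. This function has integral $\vol B(2)$ over $\Ga'\bs G$ and is bounded by $m(y)=m(\ga_0y)$. Unfolding gives
$$
\int_{\Ga'\bs G}F_y(gb^{-1})F_{\ga_0y}(g)\,dg=\sum_{\ga\in\Ga'\ga_0}\vol\{w\in B(2):y^{-1}\ga ywb^{-1}\in B(2)\}.
$$
Integrate over $b\in B(Z,2R)$. Each $\ga$ that we are counting contributes $(\vol B(2))^2$ on the right. On the left we apply (\ref{eqn:mixing}), noting that $\|b\|\ge\|\exp Z\|/4R^2$.
\qed

\subsection{Hypersurfaces}

Let $V_d\subset\Q[\bG]$ consist of the restrictions of the polynomials of degree at most $d$ in the matrix entries. Call $f\in V_d$ \emph{integral} if it comes from such a polynomial with integer coefficients. Both notions are preserved by translation by $\Ga$. Fix nested bases of the spaces $V_d$ consisting of monomials, and call $f$ \emph{primitive} if its coordinates are coprime integers. A \emph{hypersurface of degree $d$} is the zero set of a non-zero $f\in V_d$. A subset of $\Ga$ is \emph{$d$-dense} if it lies in no such hypersurface.

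\begin{lemma}
\label{lem:gauss}
Let $d\ge2$. Every divisor in $\Q[\bG]$ of a non-zero element of $V_d$ lies in $V_{Cd}$. Moreover there is a positive integer $D_d\le\exp(d^C)$ with the following properties.

a) If $q$ is primitive and divides the integral element $F\in V_d$, then $D_dF/q$ is integral.

b) If $p\nmid D_d$, no primitive $f\in V_d$ vanishes identically on the reduction of $\bG$ modulo $p$.
\end{lemma}
\prf
Let $\xi$ be the sum of the positive coroots of $\bG_\C$. For $f\ne0$ let $\nu(f)$ be the degree in $t$ of the Laurent polynomial $f(g\xi(t)g')$. Its coefficients lie in the domain $\C[\bG\times\bG]$, so $\nu$ is additive on products. By the Peter--Weyl decomposition, $\nu(f)$ is the maximum of $\langle\la,\xi\rangle$ over the highest weights $\la$ occurring in $f$. Thus $0\le\nu\le Cd$ on $V_d$. The dominant weights form a finitely generated monoid, so conversely $f\in V_{C\nu(f)}$. This proves the first claim.

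A sufficiently long product of root subgroups gives a surjective morphism $\varphi$ from an affine space onto $\bG$, defined over a number field. On $V_{Cd}$ the map $f\mapsto f\circ\varphi$ is injective. After multiplication by a positive integer $D'\le e^{Cd}$, its matrix has at most $d^C$ entries, and these are algebraic integers whose conjugates are at most $e^{Cd}$ in absolute value. Let $D''$ be $D'$ times the absolute norm of a non-zero maximal minor. At each prime ideal $\q$ the Gauss norm of $f\circ\varphi$ is at most $|D''|_\q^{-1}$ for integral $f$. By Cramer's rule it is at least $|D''|_\q$ for primitive $f$.

Put $D_d=D''^3$. Then b) follows at once. For a) write $F=\rho qq'$ with $q'$ primitive and $\rho\in\Q$. The Gauss norm is multiplicative, so $|\rho|_\q\le|D_d|_\q^{-1}$ for all $\q$.
\qed

\begin{lemma}
\label{lem:hyper}
There is $0<\de_1<1$ such that a hypersurface of degree $d$ contains $\ll(dR)^CN(Z)^{1-\de_1}$ points of $\Ga\cap B(Z,R)$.
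\end{lemma}
\prf
We may suppose $d\ge2$. Let $\de_1=\de/n$, with $\de<1$ as in Lemma \ref{lem:count}, and put $P=N(Z)^{\de_1}$. If $P\ll d^C$, that lemma suffices. Otherwise there is a prime $p\in[P,2P]$ not dividing $D_d$. By Lemma \ref{lem:gauss} and B\'ezout's theorem, our points lie in $\ll dp^{n-1}$ residue classes modulo $p$. Strong approximation for the simply connected cover of $\bG$ gives $[\Ga_1:\Ga_1(p)]\gg p^n$. So each class contains $\ll R^CN(Z)p^{-n}$ of the points.
\qed

\subsection{Base points}

Let $\ga\in\Ga$ be semisimple, with centralisers $\Ga_\ga$ and $G_\ga$. A \emph{base point} of $\ga$ is an element $u\in G$ such that $u^{-1}\ga u$ lies in one of the chosen Cartan subgroups. Put
$$
s(u)=\#\{\ga'\in\Ga_\ga:\|u^{-1}\ga'u\|\le4\}.
$$
We call $\ga$ \emph{strongly regular} if its centraliser in $\bG$ is a maximal torus. The elements without this property lie in a fixed hypersurface.

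\begin{lemma}
\label{lem:base}
Every semisimple $\ga\in\Ga$ has a base point $u$ with $\hgt(u)\ll N(\ga)^C$ and $s(u)\ll1$. If $\ga$ is strongly regular, then $s(u)\ll1$ for every base point.
\end{lemma}
\prf
Let $\bP$ be minimal among the parabolic $\Q$-subgroups containing $\ga$, where $\bP=\bG$ is allowed. After conjugation in $\Ga$ it belongs to a fixed finite set. For each member of this set fix a $\Q$-cocharacter whose centraliser $\bL$ is a Levi subgroup and whose positive weights give the unipotent radical $\bU$. Since $\ga$ is semisimple, $\ga=u_1lu_1^{-1}$ with $u_1\in\bU(\Q)$ and $l\in\bL(\Q)$. By minimality, $l$ lies in no proper parabolic $\Q$-subgroup of $\bL$.

Let $\bL'$ be the derived group of $\bL$. The maximal $\R$-tori of $\bL$ fall into finitely many $\bL'(\R)^0$-conjugacy classes. So there are $u_2\in\bL'(\R)^0$, and $u_3$ in a fixed finite subset of $G$, such that the $G$-component $u$ of $u_1u_2u_3$ is a base point. We claim that
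\begin{equation}
\label{eqn:stable}
\|u^{-1}w\|\gg1\quad\text{whenever }0\ne w\in\textstyle\bigwedge^j\La\text{ and }\ga w=\pm w.
\end{equation}

Let $w_0$ be the non-zero component of $w$ of lowest weight for the cocharacter. It has bounded denominator. It is also the lowest component of $u_1^{-1}w$, so $lw_0=\pm w_0$ and $\|u^{-1}w\|\gg\|u_2^{-1}w_0\|$. Suppose that $0$ lies in the closure of the $\bL'$-orbit of $w_0$. Kempf's theorem (\cite{Kempf}, Corollary 3.5 and Theorem 4.2) then attaches to the line through $w_0$ a canonical proper parabolic $\Q$-subgroup of $\bL'$. This is normalised by $l$, contrary to minimality. Hence one of a fixed finite set of homogeneous $\bL'$-invariant polynomials, with integer coefficients and positive degree, is non-zero at $w_0$. Its absolute value there is $\gg1$, and (\ref{eqn:stable}) follows.

For $0\ne X\in\La$ apply (\ref{eqn:stable}) to $w=X\wedge\ga X\wedge\dots\wedge\ga^{j-1}X$, with $j$ maximal such that $w\ne0$. Since $\|u^{-1}\ga u\|\le N(\ga)$, we get $\|u^{-1}X\|\gg N(\ga)^{-C}$. Lemma \ref{lem:height} now bounds $\hgt(u)$.

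If $s(u)$ is large, the pigeonhole principle gives $1\ne\ga'\in\Ga_\ga$ for which the matrix $u^{-1}\ga'u$ is very close to the identity. Its characteristic polynomial is integral, so $\ga'$ is unipotent. This is impossible when $\ga$ is strongly regular. In general a bounded multiple $X$ of $\log\ga'$ lies in $\La$, is fixed by $\ga$, and has $\|u^{-1}X\|$ very small. For the base point constructed above this contradicts (\ref{eqn:stable}).
\qed

\subsection{Ordinary classes}

Let $k$ be the algebra of rational $n\times n$ matrices commuting with $\bG$, and put $\de_2=\de_1/2n^2$. Let $x$ be large and $\ep>0$. We call $\ga\in\Ga$ with $1<N(\ga)\le2x$ \emph{ordinary} if

(1) $\ga$ is strongly regular;

(2) there is a base point $u$, say with $u^{-1}\ga u\in H$, such that $\|u\|\le x^\ep$ and $\hgt\le x^\ep$ on all of $uH$;

(3) every integer matrix of norm at most $x^{\de_2}$ which commutes with $\ga$ lies in $k$.

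For each ordinary $\ga$ we fix such a $u$ and write $u^{-1}\ga u=t_\ga\exp Z_\ga$. A conjugacy class is ordinary if it contains an ordinary element, and we then represent it by such an element.

The orbit $\Ga\bs\Ga uH$ is closed, since $G_\ga=uHu^{-1}$ is the centraliser of a lattice element. By (2) it is compact. So $u^{-1}\Ga_\ga u$ projects to a lattice $L_\ga$ in $\a$. As $\bG$ has trivial centre, (3) shows that $\|u^{-1}\ga'u\|\ge x^{\de_2-2\ep}$ for $1\ne\ga'\in\Ga_\ga$. Therefore, if $\ep\le\de_2/4$,
\begin{equation}
\label{eqn:minimum}
\Ga_\ga\cong L_\ga,\quad\text{and every non-zero vector of }L_\ga\text{ has length}\gg\log x.
\end{equation}
In particular $\la_\ga=\vol(\Ga_\ga\bs G_\ga)$ is the covolume of $L_\ga$, and $\la_\ga\gg(\log x)^{\dim A}$.

For $E\subset G$ let $K_E(y)=\#\{\ga\in\Ga:y^{-1}\ga y\in E\}$. The contribution of a class $[\ga]$ to the integral of $K_E$ over a set $\Omega\subset\Ga\bs G$ is
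\begin{equation}
\label{eqn:unfold}
\vol\{y\in\Ga_\ga\bs G:\Ga y\in\Omega,\ y^{-1}\ga y\in E\}.
\end{equation}
Let $u$ be a base point, and suppose that $y^{-1}\ga y\in E$ for all $y\in uB(2)$. Then (\ref{eqn:unfold}) is $\gg1/s(u)$ if $\Omega$ contains $\Ga uB(2)$. For an ordinary $\ga$ with its chosen base point, it is $\gg\la_\ga$ if $\Omega$ contains $\Ga uHB(2)$.

\begin{proposition}
\label{pro:ordinary}
There is $0<\ep_0\le\de_2/4$ such that the following hold uniformly for $0<\ep\le\ep_0$.

a) The number of semisimple classes with $1<N(\ga)\le2x$ which are not ordinary is $\ll x^{1-\de\ep}(\log x)^C$.

b) For each $H$ and $Z\in\a$, the sum of $\la_\ga$ over the ordinary classes belonging to $H$ with $|Z_\ga-Z|\le1$ is $\ll N(Z)+N(Z)^{1-\de}(\log x)^C$.
\end{proposition}
\prf
The sum in b) is $\ll\int_{\hgt\le2x^\ep}K_{B(Z,C)}(y)\,dy$, so b) follows from Lemmas \ref{lem:height} and \ref{lem:count}.

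For a), call a class \emph{high} if it has a base point with $x^\ep\le\hgt(u)\le x^C$ and $s(u)\le C$, the constants being large enough for Lemma \ref{lem:base}. There are $\ll(\log x)^C$ grid points $Z$ with $N(Z)\ll x$. By the same two lemmas, the number of high classes is
$$
\ll\sum_Z\int_{x^\ep/2\le\hgt\le2x^C}K_{B(Z,C)}(y)\,dy\ll x^{1-\de\ep}(\log x)^C.
$$

By Lemma \ref{lem:base}, any other class has a representative $\ga$ with a base point satisfying $\|u\|<x^\ep$. Then $\ga\in B(Z,Cx^\ep)$ for one of these grid points. If (1) holds, so does (2). Indeed, otherwise the connected set $uA$ would contain a base point of height exactly $x^\ep$, and the class would be high. If (1) or (3) fails, then $\ga$ lies on one of $\ll x^{n^2\de_2}=x^{\de_1/2}$ hypersurfaces of bounded degree. By Lemma \ref{lem:hyper} there are $\ll x^{1-\de_1/2+C\ep}(\log x)^C$ such elements.
\qed

\section{Analysis of the Centralisers}
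\label{ch:cent}

Throughout this section
$$
M=(\log x)^\kappa,\qquad\ep=M^{-C_1}.
$$
The constant $C_1$ will be fixed at the end of the argument, and $\kappa$ after it. The other constants depend on neither. Taking $\kappa$ small and $x$ large, we may assume that $\ep\le\ep_0$, that $\ep\log x\ge(\log x)^{1/2}$, and that $\exp(M^C)\le x^\ep$ for each of the finitely many constants $C$ which occur. Factors of size $\exp(M^C)$ will be absorbed in this way.

Fix $H=TA$ and $Z,Z^*\in\a$ with $N(Z)\ll x$ and $|Z^*|\le M\log x$. Suppose that
\begin{equation}
\label{eqn:separated}
|\beta(Z)-\beta'(Z)|\ge M^{-1}\log x
\end{equation}
for any two distinct weights $\beta,\beta'$ of $\a$ on $\g_\R$. Let $\CB=\CB(Z,Z^*)$ be the set of ordinary elements $\ga$ belonging to $H$ with the following two properties. First, $|Z_\ga-Z|\le1$. Second, some $\ga^*\in\Ga_\ga$ is not a power of $\ga$ and has its image in $L_\ga$ within distance $1$ of $Z^*$. We fix one such $\ga^*$ for each $\ga\in\CB$. Note that $\|\ga^*\|\le x^{CM}$.

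\begin{theorem}
\label{thm:cent}
For suitable $C_1$ and $\kappa>0$ and all large $x$ we have $\#\CB\le x^{1-\ep}$.
\end{theorem}

We first show that, on small pieces of $\CB$, the element $\ga^*$ is a rational function of $\ga$. We then show that this function has poles, and that the poles make its integral values rare.

\subsection{An approximate inverse}

\begin{lemma}
\label{lem:inverse}
There is a matrix $R$ with entries in $V_a\otimes\R$, where $1\le a\le M^C$, such that for all $\ga\in\CB$ the matrix $R(\ga)\ga^*$ and its inverse have norm at most $x^{3\ep}$.
\end{lemma}
\prf
Number the weights so that $\beta_1(Z)<\dots<\beta_l(Z)$. Let $J=\lceil CM^2\rceil$ with $C$ large, and for $j<l$ put
$$
q_j=e^{J(\beta_j(Z)+\beta_{j+1}(Z))/2},\qquad p_j=q_j\,e^{\beta_{j+1}(Z^*)-\beta_j(Z^*)}.
$$
Define $F=F_1/F_2$, where
$$
F_1(z)=e^{-\beta_l(Z^*)}\prod_{j<l}(z^J+p_j),\qquad F_2(z)=\prod_{j<l}(z^J+q_j).
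$$
Let $z\in\C$ satisfy $\log|z|=\beta_i(Z)+O(1)$. By (\ref{eqn:separated}) and the choice of $J$, we have $|z|^J\ge2\max(p_j,q_j)$ for $j<i$, and $|z|^J\le\frac12\min(p_j,q_j)$ for $j\ge i$. Hence
$$
|F(z)|\asymp e^{-\beta_i(Z^*)},\qquad|F_2(z)|=e^{O(J)}F_2(e^{\beta_i(Z)}).
$$
On the weight space of $\beta_i$, the operators $u^{-1}\ga u$ and $u^{-1}\ga^*u$ are orthogonal maps multiplied by $e^{\beta_i(Z)+O(1)}$ and $e^{\beta_i(Z^*)+O(1)}$ respectively. So $u^{-1}F(\ga)\ga^*u$ and its inverse are bounded. Put
$$
R(y)=\frac{\adj(F_2(y))\,F_1(y)}{\det F_2(\exp Z)},
$$
where $\adj$ is the adjugate. Then $R(\ga)=\pm e^{O(J)}F(\ga)$, and the lemma follows from $\|u\|\le x^\ep$.
\qed

\subsection{Interpolation}

A \emph{cluster of radius $\eta$} is a set $\CB\cap\ga_0B(x^\eta)$ with $\ga_0\in\Ga$.

\begin{proposition}
\label{pro:interpolation}
Let $\rho\le\de_2$ be bounded below by a fixed negative power of $M$. There are $m\le M^C$ and $\eta\in[M^{-C},1]$, with $C$ depending on that power, for which the following holds when $\ep\le\rho/10$. For every $m$-dense cluster $S$ of radius at most $\eta$ there is a matrix $v$ with integral entries in $V_m$ such that

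a) $\det v$ is not identically zero, and $v(y)$ commutes with $y$ for all $y\in\bG$;

b) for all $\ga\in S$ the matrix $(\ga^*)^{-1}v(\ga)$ lies in $k$ and has norm at most $x^\rho$.
\end{proposition}
\prf
Let $\tau=\de\rho/M$ with $\de$ small. Since $\dim V_d$ grows polynomially in $d$, there is a multiple $m$ of $a$, with $2a\le m\le M^C$, such that
$$
\dim V_m\le(1+\tau)\dim V_{m-a}.
$$
As $S$ is $m$-dense, there are sets $S_0\subset S_1\subset S$ for which restriction gives isomorphisms $V_{m-a}\cong\Q^{S_0}$ and $V_m\cong\Q^{S_1}$.

Write $S\subset\ga_0B(x^\eta)$ and use the monomial bases in the variable $\ga_0^{-1}y$. Their values on $S$ are integers of size at most $(Cx^\eta)^m$. Let $\Delta\ne0$ be the determinant of the first isomorphism. For $\ga\in S_0$ let $P_\ga\in V_{m-a}$ take the value $\Delta$ at $\ga$ and vanish on the rest of $S_0$. By Cramer's rule $P_\ga$ is integral. By the same rule, the number
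$$
Y=(2x^\eta)^{m^C}
$$
bounds $|\Delta|$ and the values of the $P_\ga$ on $S$, and
\begin{equation}
\label{eqn:lagrange}
\max_S\|f\|\le Y\max_{S_1}\|f\|
\end{equation}
for every matrix $f$ with entries in $V_m\otimes\R$. Choose $\eta$ so that $Y\le x^{\rho/10}$.

We look for $v$ in the form
$$
v=\sum_{\ga\in S_0}n_\ga P_\ga\,\ga^*,\qquad n_\ga\in\Z,
$$
and require that $v$ vanish on $S_1\smallsetminus S_0$. These are at most $n^2\tau\,\#S_0$ linear equations in $\#S_0$ unknowns, with integer coefficients of size at most $x^{CM}$. Siegel's lemma gives a non-zero solution with $|n_\ga|\le x^{CM\tau}\le x^{\rho/10}$. On $S_0$ we have $v(\ga)=n_\ga\Delta\ga^*$, so $\det v\ne0$. The commutator $yv(y)-v(y)y$ has entries in $V_m$ and vanishes on $S_1$. It is therefore zero, which proves a).

The matrix $Rv$ also has entries in $V_m$, and its norm on $S_1$ is at most $x^{2\rho/10+3\ep}$. By (\ref{eqn:lagrange}) and Lemma \ref{lem:inverse}, for every $\ga\in S$ the integer matrix
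$$
(\ga^*)^{-1}v(\ga)=\left(R(\ga)\ga^*\right)^{-1}R(\ga)v(\ga)
$$
has norm at most $x^{3\rho/10+6\ep}\le x^\rho$. It commutes with $\ga$, so it lies in $k$ by condition (3).
\qed

\subsection{The polar divisor}

\begin{lemma}
\label{lem:power}
Let $\Phi:\bG\to\bG$ be a morphism of $\Q$-varieties such that $\Phi(y)$ commutes with $y$ for all $y$. Then there is $j\in\Z$ with $\Phi(y)=y^j$ for all $y\in\bG(\Q)$.
\end{lemma}
\prf
Work over $\C$ and let $\bT$ be a maximal torus. The element $\Psi(g,t)=g^{-1}\Phi(gtg^{-1})g$ commutes with $t$. So it lies in $\bT$ for strongly regular $t\in\bT$, and by density for all $t\in\bT$. An invertible regular function on a connected algebraic group is a constant times a character \cite{Rosenlicht}. Applying this on $\bG\times\bT$ we get $\Psi(g,t)=t_0\chi(t)$ for an endomorphism $\chi$ of $\bT$. Taking $t=1$ shows that $t_0$ is central, so $t_0=1$. Replacing $g$ by $gw$, with $w$ normalising $\bT$, shows that $\chi$ commutes with the Weyl group.

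By Schur's lemma, $\chi$ is a power map $t\mapsto t^{j_i}$ on the $i$th simple factor. Hence the $i$th component of $\Phi(y)$ is that of $y^{j_i}$, first for semisimple $y$ and then for all $y$. For rational $y$ the element $\Phi(y)y^{-j_1}$ is rational and has trivial first component, so it is trivial.
\qed

The Picard group of $\bG$ is finite (\cite{Sansuc}, Lemme 6.9). Let $e_0$ be its order.

\begin{proposition}
\label{pro:pole}
Let $S$ and $v$ be as in Proposition \ref{pro:interpolation}, and suppose that $S$ is $Cm$-dense with $C$ large. Then there is a non-constant primitive $q\in V_{Cm}$ with the following property. If $v'$ is a matrix with entries in $V_{m'}$, and $(\ga^*)^{-1}v'(\ga)\in k$ on an $(nm+m')$-dense subset of $S$, then $q$ divides $(\det v')^{e_0}$.
\end{proposition}
\prf
Let $\bC$ be the centraliser of $\bG$ in $\GL_n$, that is, the unit group of $k$. The product $\bC\bG\cong\bC\times\bG$ is closed in $\GL_n$. Its closure in the space of all matrices is defined by fixed equations and contains $v(S)$. By the density of $S$ it contains $v(\bG)$. So $v$ maps $U=\{\det v\ne0\}$ into $\bC\bG$, and projection gives a $\Q$-morphism $\Phi:U\to\bG$. The element $\Phi(y)$ commutes with $y$, and $\Phi(\ga)=\ga^*$ on the non-empty set $S\cap U$.

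Since $\ga^*$ is not a power of $\ga$, Lemma \ref{lem:power} shows that $\Phi$ does not extend to $\bG$. As $\bG$ is normal, some matrix entry of $\Phi$ has a pole along a prime divisor $\mathscr D$. Let $q\in\Q[\bG]$ be a primitive function with divisor $e_0\mathscr D$. It divides $(\det v)^{e_0}$, so it lies in $V_{Cm}$ by Lemma \ref{lem:gauss}.

Now let $v'$ be given. We may suppose that $U'=\{\det v'\ne0\}$ is not empty. The matrix $v'\adj(v)$ takes values in $k$ on an $(nm+m')$-dense set, hence in $k\otimes\C$ everywhere. Thus $v'(y)\in\bC v(y)$ on $U\cap U'$. It follows that $v'$ maps $U'$ into $\bC\bG$, and that its projection extends $\Phi$ to $U'$. Therefore $\det v'$ vanishes on $\mathscr D$.
\qed

\subsection{Comparison of two scales}

\begin{lemma}
\label{lem:cover}
Let $\CB_1\subset\CB$ and $10\ep\le\eta\le1$. Suppose that the intersection of $\CB_1$ with each cluster of radius $\eta$ is covered by at most $Q$ hypersurfaces of degree $M^C$. Then $\#\CB_1\le Q\,x^{1-\de_1\eta/2+C\ep}$.
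\end{lemma}
\prf
Put $s=\eta/2$ and let $\ga\in\CB_1$. By condition (2) we can write
$$
u\,t_\ga\exp((1-s)Z_\ga)=\ga_0u',\qquad\ga_0\in\Ga,\quad\|u'\|\le x^\ep.
$$
Then $\ga_0\in B((1-s)Z,Cx^\ep)$ and
$$
\ga_0^{-1}\ga=u'\exp(sZ_\ga)u^{-1}\in B(sZ,Cx^\ep)\subset B(x^\eta).
$$
By Lemma \ref{lem:count} there are at most $x^{1-s+C\ep}$ possibilities for $\ga_0$. For each of them, Lemma \ref{lem:hyper} leaves at most $Qx^{s(1-\de_1)+C\ep}$ possibilities for $\ga_0^{-1}\ga$.
\qed

\noindent{\bf Proof of Theorem \ref{thm:cent}: }
Apply Proposition \ref{pro:interpolation} with $\rho=\de_2$ to obtain $m$ and $\eta$. Apply it again with
$$
\rho'=\min\left(\de_2,\frac{\de_1\eta}{8ne_0}\right)
$$
to obtain $m'$ and $\eta'$. We may assume $\eta'\le\eta/4$. Let $d=C(m+m')$ with $C$ large. For each $d$-dense cluster $S'$ of radius $\eta'$, fix a matrix $v'$ given by the second application. Let $\CB'$ be the set of $\ga$ which lie in some such $S'$ and satisfy $\det v'(\ga)\ne0$ for the corresponding $v'$.

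The complement of $\CB'$ meets every cluster of radius $\eta'$ inside a single hypersurface of degree $d$. By Lemma \ref{lem:cover},
$$
\#(\CB\smallsetminus\CB')\le x^{1-\de_1\eta'/2+C\ep}.
$$

Next fix $\ga_0\in\Ga$ and let $\ga\in\CB'\cap\ga_0B(x^{\eta/2})$, with $S'$ and $v'$ as above. Then $S'\subset\ga B(x^{2\eta'})$, so $S'$ is contained in $S=\CB\cap\ga_0B(x^\eta)$. In particular $S$ is $d$-dense. Proposition \ref{pro:pole} gives a non-constant primitive $q$, depending only on $\ga_0$, which divides $(\det v')^{e_0}$. Since $\det\ga^*=1$, we have $0<|\det v'(\ga)|\le x^{n\rho'}$. By Lemma \ref{lem:gauss} the integer $q(\ga)$ therefore satisfies
$$
|q(\ga)|\le\exp(M^C)\,x^{ne_0\rho'}\le x^{\de_1\eta/8+\ep}.
$$
So $\CB'\cap\ga_0B(x^{\eta/2})$ is covered by at most $3x^{\de_1\eta/8+\ep}$ level sets of $q$. Lemma \ref{lem:cover}, with radius $\eta/2$, gives
$$
\#\CB'\le x^{1-\de_1\eta/8+C\ep}.
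$$
The numbers $\eta$, $\eta'$ and $\rho'$ are at least $M^{-C}$. For $C_1$ large all the conditions imposed on $\ep$ hold, and the two bounds add up to at most $x^{1-\ep}$.
\qed

\section{A Prime Geodesic Theorem for Irreducible Lattices}
\label{ch:PGT}

Let $G$ and $\Ga$ be as in Section \ref{ch:points}. Let $\pi(x)$ be the number of conjugacy classes of semisimple $\ga\in\Ga$ with $1<N(\ga)\le x$. If $\Ga$ is torsion free, these are the free homotopy classes of closed geodesics of norm at most $x$ in $\Ga\bs G/K$.

For a Cartan subgroup $H=TA$ let $W(G,H)$ be its normaliser in $G$ modulo $H$. Let $W_I(H)$ be the Weyl group of the system of imaginary roots, that is, of the roots of $(G,H)$ which are trivial on $A$. Define
$$
c_G=\sum_{H:\ \dim A=1}\frac{2\,|W_I(H)|}{|W(G,H)|},
$$
the sum being over conjugacy classes. The dimension of $A$ takes every value from $\rank G-\rank K$ to the real rank. So $c_G>0$ if and only if $\rank G-\rank K\le1$.

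\begin{theorem}\textnormal{(Prime Geodesic Theorem)}
\label{thm:PGT}
There is $\kappa>0$ such that, as $x\to\infty$,
$$
\pi(x)=c_G\li(x)+O\left(\frac{x}{(\log x)^{1+\kappa}}\right),
$$
where $\li(x)=\int_2^xdt/\log t$. For all but $O(x/(\log x)^{1+\kappa})$ of the classes, $G_\ga$ is a Cartan subgroup of split rank one.
\end{theorem}

For $\SL_3(\R)$ the sum defining $c_G$ has one term, in which both Weyl groups have order two. For $\PSL_4(\R)$ it has one term, in which both have order four. So $c_G=2$ in these two cases. For $\PSL_d(\R)$ with $d\ge5$ we have $c_G=0$, and for $\PSL_2(\R)^d$ we have $c_G=2^{d-1}d$.

Call a class \emph{primitive} if its elements are not proper powers in $\Ga$.

\begin{corollary}
\label{cor:zeta}
Let $R_\Ga(s)=\prod(1-N(\ga)^{-s})$, the product being over all primitive semisimple classes with $N(\ga)>1$. It converges for ${\rm Re}(s)>1$, and $(s-1)^{-c_G}R_\Ga(s)$ extends to a continuous function without zeros on ${\rm Re}(s)\ge1$.
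\end{corollary}

Let $\mathscr F_d$ be the set of monic irreducible $f\in\Z[X]$ of degree $d$ whose roots $\alpha_i$ have product one. Put $N(f)=\prod_{i,j}\max(1,|\alpha_i/\alpha_j|)$. Let $h(f)$ be the number of classes of fractional ideals, invertible or not, of the order $\Z[X]/(f)$.

\begin{corollary}
\label{cor:class}
For $d\ge3$ there is $\kappa>0$ such that
$$
\sum_{f\in\mathscr F_d,\ N(f)\le x}h(f)=b_d\li(x)+O\left(\frac{x}{(\log x)^{1+\kappa}}\right),
$$
where $b_3=b_4=2$ and $b_d=0$ for $d\ge5$. The fields of unit rank at least two contribute only to the remainder.
\end{corollary}

Let $\pi_H(x)$ count the strongly regular classes with $1<N(\ga)\le x$ which are conjugate in $G$ into $H$. It is zero if $H$ is compact. Proposition \ref{pro:ordinary} with $\ep=\ep_0$, together with $\la_\ga\gg1$, gives
\begin{equation}
\label{eqn:split}
\pi(x)=\sum_H\pi_H(x)+O(x^{1-\de}),\qquad\pi(x)\ll x(\log x)^C.
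\end{equation}
We treat each $H$ separately, and may use a different $\ep$ for each.

\subsection{Estimating $\pi_H(x)$ for $\dim A\ge2$}

\begin{proposition}
\label{pro:higher}
If $r=\dim A\ge2$, then $\pi_H(x)\ll x/(\log x)^{1+\kappa}$.
\end{proposition}
\prf
Take $M$ and $\ep$ as in Section \ref{ch:cent}. By Proposition \ref{pro:ordinary} we need only count ordinary classes with $N(\ga)>\sqrt x$. Attach to each a grid point $Z$ with $|Z_\ga-Z|\le1$.

For $j\asymp\log x$ there are $\ll(\log x)^{r-1}$ grid points with $j\le\log N(Z)<j+1$. Only $\ll M^{-1}(\log x)^{r-1}$ of them violate (\ref{eqn:separated}), because no facet of the unit ball of $\log N$ lies in a hyperplane through the origin. By Proposition \ref{pro:ordinary} the sum of all the $\la_\ga$ is $\ll x(\log x)^{r-1}$, and the part violating (\ref{eqn:separated}) is $\ll M^{-1}x(\log x)^{r-1}$. Since $\la_\ga\gg(\log x)^r$, this part consists of $\ll x/(M\log x)$ classes.

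Now assume (\ref{eqn:separated}). Suppose that $L_\ga$ contains a vector of length at most $\frac12M\log x$ which is linearly independent of $Z_\ga$. Then $\ga\in\CB(Z,Z^*)$ for some grid point $Z^*$. By Theorem \ref{thm:cent} there are $\ll x^{1-\ep}(\log x)^C$ such classes, which is negligible.

For the remaining classes, the second successive minimum of $L_\ga$ is at least $\frac12M\log x$. By (\ref{eqn:minimum}) and Minkowski's second theorem, $\la_\ga\gg M(\log x)^r$. So there are $\ll x/(M\log x)$ of them.
\qed

\subsection{The kernel on the diagonal}

From now on $\ep\le\ep_0$ is a small fixed constant. We say that a function on $G$ has \emph{slope} at most $L$ if it is $L$-Lipschitz along the curves $\exp(sX)g$ and $g\exp(sX)$, for all $g\in G$ and all unit vectors $X\in\Lie G$.

\begin{lemma}
\label{lem:kernel}
Let $N(Z)\ll x$. Let $f\ll1$ be supported in $B(Z,C)$ and have slope at most $x^\ep$. If $\ep$ is small enough, then
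$$
\int_{\hgt\le x^{2\ep}}\sum_{\ga\in\Ga}f(y^{-1}\ga y)\,dy=\int_Gf(g)\,dg+O(x^{1-\de\ep}).
$$
\end{lemma}
\prf
Let $\|y\|\le x^{2\ep}$. Let $\omega\ge0$ be a smooth function of integral one, supported within distance $\tau<1$ of the identity, with Sobolev norm $\ll\tau^{-C}$. Replace $f(g)$ by $\iint f(b_1^{-1}gb_2)\omega(b_1)\omega(b_2)\,db_1\,db_2$. Only elements $\ga\in B(Z,Cx^{2\ep})$ are involved, so by Lemma \ref{lem:count} the sum changes by $O(\tau x^{1+C\ep})$. With $F(g)=\sum_\ga\omega(y^{-1}\ga g)$, the new sum equals
$$
\int_Gf(b)\int_{\Ga\bs G}F(gb^{-1})F(g)\,dg\,db.
$$
The Sobolev norm of $F$ is $\ll\tau^{-C}x^{C\ep}$. Apply (\ref{eqn:mixing}) and take for $\tau$ a small negative power of $x$. This gives
$$
\sum_\ga f(y^{-1}\ga y)=\frac{1}{\vol(\Ga\bs G)}\int_Gf+O(x^{1-\de+C\ep}).
$$
Now integrate over $y$ and use Lemma \ref{lem:height} b).
\qed

\subsection{Estimating $\psi_H(x)$}

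Let $\dim A=1$. For $x'\le x$ let $\psi_H(x')$ be the sum of $\la_\ga$ over the classes belonging to $H$ which are ordinary with respect to $x$ and satisfy $N(\ga)\le x'$.

For $g\in G$ let $D(g)$ be the coefficient of $z^{\dim H}$ in $\det(z+1-\Ad(g)\mid\Lie G)$. This is a class function, and for $h\in H$ it is the product of $1-\alpha(h)$ over all roots. For $t\in T$ let $D_I(t)\ge0$ be the corresponding product over the imaginary roots. Then
\begin{equation}
\label{eqn:disc}
|D(ta)|=D_I(t)N(a)\left(1+O(N(a)^{-\de})\right),\qquad\int_TD_I(t)\,dt=|W_I(H)|.
\end{equation}
The second formula follows from Weyl's denominator formula and the orthogonality of the characters of $T$.

Let $\sqrt x\le x_1\le x$, and choose $Z\in\a$ with $N(Z)=x_1$. Put $\si=x^{-\de_3}$, where the constant $\de_3>0$ is small in terms of $\ep$.

\begin{lemma}
\label{lem:wall}
The sum of $\la_\ga$ over the ordinary classes belonging to $H$ with $x_1/2\le N(\ga)\le3x_1$ and $D_I(t_\ga)\le2\si$ is $O(x^{1-\de})$.
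\end{lemma}
\prf
By symmetry we may assume $Z_\ga=Z+O(1)$. By (\ref{eqn:unfold}) and (\ref{eqn:disc}), the sum is $\ll\int_{\hgt\le2x^\ep}K_E(y)\,dy$, where
$$
E=\{g\in B(Z,C):|D(g)|\le C\si x_1\}.
$$
The function $D$ is a linear combination of the traces of the operators $\bigwedge^j\Ad(g)$, whose norms on $B(Z,C)$ are $\ll x_1$. So $D/x_1$ has bounded slope there. By convolving the characteristic function of a larger set $B(Z,C')$ on both sides with a fixed bump function, we obtain a cutoff of bounded slope which equals one on $B(Z,C)$. Multiply it by $\max(0,2-|D|/C\si x_1)$. The result $f$ majorises the characteristic function of $E$ and has slope $\ll\si^{-1}$. By Lemma \ref{lem:kernel} it is enough to show that $\int f\ll\si^\de x_1$.

Let $\a_0\supset\a$ be maximal abelian in $\p$. The support of $f$ consists of elements $k_1\exp(Z'+Z)k_2$ with $k_i\in K$ and $Z'\in\a_0$ bounded, and in these coordinates the Haar density is $\ll x_1$. The functions
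$$
(k_0,Z')\mapsto x_1^{-1}D(k_0\exp Z'\exp Z)
$$
lie in a fixed finite dimensional space of analytic functions on the connected manifold $K\times\a_0$. By (\ref{eqn:disc}) they are $\gg1$ in absolute value at a fixed point $(t_0,0)$ with $D_I(t_0)>0$. On a fixed compact set, such a function is $O(\si)$ only on a subset of measure $O(\si^\de)$ (\cite{KM}, Proposition 3.4). Taking $k_0=k_2k_1$ completes the proof.
\qed

\begin{proposition}
\label{pro:psi}
Uniformly for $x'\le x$ we have
$$
\psi_H(x')=\frac{2\,|W_I(H)|}{|W(G,H)|}\,x'+O(x^{1-\de}).
$$
\end{proposition}
\prf
By Proposition \ref{pro:ordinary} we have $\psi_H(\sqrt x)\ll\sqrt x(\log x)^C$. So it suffices to treat a range $x_1<N(\ga)\le x_2$ with $x_2\le\min(2x_1,x)$.

Let $\phi:H\to[0,1]$ be smooth, with first derivatives $\ll\si^{-1}$. Suppose that it is supported where $D_I(t)\ge\si$ and $x_1/2\le N(a)\le\min(3x_1,2x)$. Fix $\omega\in C_c^\infty(G/H)$ with $\omega\ge0$ and integral one, and define
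$$
f(g)=\sum_{(bH,h):\ bhb^{-1}=g}\omega(bH)\phi(h).
$$
Over the regular set the map $(bH,h)\mapsto bhb^{-1}$ is a covering of its image, with group $W=W(G,H)$. So $f$ is smooth and bounded. For regular $h$ its orbital integral over $G/H$ is $\sum_{w\in W}\phi(wh)$. Weyl's integration formula gives $\int_Gf=\int_H\phi\,|D|$.

Up to the bounded operator $\Ad(b)$, the differential of this map is the identity on $\Lie H$. On the orthogonal complement it is $\Ad(h^{-1})-1$ or $1-\Ad(h)$, according as we use the left or the right trivialisation of the tangent bundle. These operators are normal, and their eigenvalues are $\gg\si$ in absolute value on the support of $\phi$. Hence $f$ has slope $\ll\si^{-1}$. Splitting $\phi$ according to the two half-lines of $\a$, we can apply Lemma \ref{lem:kernel} with $Z$ and with $-Z$.

We unfold the left hand side of that lemma into conjugacy classes. Let $\ga$ be ordinary and $f(y^{-1}\ga y)\ne0$. Then $\ga$ belongs to $H$ and $y\in uHB(C)$, so $\hgt(y)\le x^{2\ep}$. The class therefore contributes exactly $\la_\ga\sum_w\phi(w(t_\ga\exp Z_\ga))$. Any other class which meets the support of $f$ is semisimple. On enlarging $\Ga_\ga\bs G$ to $\langle\ga\rangle\bs G$ we see that it contributes at most $|W|\log N(\ga)$. Proposition \ref{pro:ordinary} now gives
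$$
\sum_{[\ga]\ {\rm ordinary}}\la_\ga\sum_{w\in W}\phi\left(w(t_\ga\exp Z_\ga)\right)=\int_H\phi(h)|D(h)|\,dh+O(x^{1-\de}).
$$

Take $\phi(ta)=\phi_1(D_I(t))\,\phi_2(\log N(a))$, which is $W$-invariant. Here $\phi_1$ vanishes below $\si$ and equals one above $2\si$. The function $\phi_2$ is an upper or a lower approximation to the characteristic function of $(\log x_1,\log x_2]$, differing from it only within $\si$ of the end points. Lemma \ref{lem:wall} allows us to drop $\phi_1$ on the left. By (\ref{eqn:disc}) the integral on the right is $2|W_I(H)|(x_2-x_1)+O(x^{1-\de})$, the factor $2$ coming from the two half-lines.
\qed

\subsection{Estimating $\pi(x)$}

\noindent{\bf Proof of Theorem \ref{thm:PGT}: }
Let $\dim A=1$ and let $\ga$ be an ordinary element belonging to $H$. By (\ref{eqn:minimum}) the group $\Ga_\ga$ is infinite cyclic. So $\ga=\ga_0^j$ for a generator $\ga_0$ and some $1\le j\ll1$, and $\la_\ga=\log N(\ga_0)$. The classes with $j\ge2$ and $N(\ga)\le x$ number $\ll\pi(\sqrt x)$, which is negligible by (\ref{eqn:split}). For the others $\la_\ga=\log N(\ga)$. Partial summation in Proposition \ref{pro:psi}, together with Proposition \ref{pro:ordinary} a), gives
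$$
\pi_H(x)=\frac{2\,|W_I(H)|}{|W(G,H)|}\li(x)+O(x^{1-\de}).
$$
The theorem follows from this, Proposition \ref{pro:higher} and (\ref{eqn:split}).
\qed

\noindent{\bf Proof of Corollary \ref{cor:zeta}: }
The norms greater than one are bounded away from one, so there are $\ll\pi(\sqrt x)\log x$ imprimitive classes of norm at most $x$. Hence the primitive classes have counting function $c_G\li(x)+E(x)$ with $\int_2^\infty|E(x)|x^{-2}dx<\infty$. The function $\int_2^\infty x^{-s}dx/\log x+\log(s-1)$ is entire. By partial summation, $\log R_\Ga(s)-c_G\log(s-1)$ extends continuously to ${\rm Re}(s)\ge1$.
\qed

\noindent{\bf Proof of Corollary \ref{cor:class}: }
By \cite{LM}, $h(f)$ is the number of $\GL_d(\Z)$-classes of integer matrices with characteristic polynomial $f$. The unit rank of the field is the split rank of the centraliser, and only finitely many $f$ have $N(f)=1$. We apply the theorem to $\Ga=\PSL_d(\Z)$. An ordinary class has compact $\Ga_\ga\bs G_\ga$, so its characteristic polynomial is irreducible.

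Each class of $\Ga$ comes from at most two classes of $\SL_d(\Z)$. So we may ignore the classes which are not ordinary or have split rank at least two, and this settles $d\ge5$. For $d=3$ conjugacy in $\Ga$ and in $\GL_3(\Z)$ agree, so $b_3=c_G=2$.

Let $d=4$. A strongly regular class of $\Ga$ comes from exactly two classes of $\SL_4(\Z)$, since an element conjugating $\ga$ to $-\ga$ would lie in the abelian Cartan subgroup containing $\ga$. In split rank one the field is totally complex, so all its units have norm one. Each $\GL_4(\Z)$-class then splits into two $\SL_4(\Z)$-classes. The two factors cancel, and $b_4=c_G=2$.
\qed

\begin{thebibliography}{99}

\bibitem{Borel} A. Borel, \emph{Introduction aux groupes arithm\'etiques}. Hermann, Paris, 1969.

\bibitem{BS} M. Burger and P. Sarnak, \emph{Ramanujan duals II}. Invent. Math. 106 (1991), 1--11.

\bibitem{Clozel} L. Clozel, \emph{D\'emonstration de la conjecture $\tau$}. Invent. Math. 151 (2003), 297--328.

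\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}. J. Reine Angew. Math. 387 (1988), 97--110.

\bibitem{DL} N.-T. Dang and J. Li, \emph{Equidistribution and counting of periodic tori in the space of Weyl chambers}. arXiv:2305.17070.

\bibitem{D1} A. Deitmar, \emph{A prime geodesic theorem for higher rank spaces}. Geom. Funct. Anal. 14 (2004), 1238--1266.

\bibitem{D2} A. Deitmar, \emph{A prime geodesic theorem for higher rank II: singular geodesics}. arXiv:math/0410553.

\bibitem{DGS} A. Deitmar, Y. Gon and P. Spilioti, \emph{A prime geodesic theorem for $\SL_3(\Z)$}. Forum Math. 31 (2019), 1179--1201.

\bibitem{DH} A. Deitmar and W. Hoffmann, \emph{Asymptotics of class numbers}. Invent. Math. 160 (2005), 647--675.

\bibitem{DP} A. Deitmar and M. Pavey, \emph{A prime geodesic theorem for $\SL_4$}. Ann. Global Anal. Geom. 33 (2008), 161--205.

\bibitem{Diao} Y. Diao, \emph{On the average of class numbers of indefinite binary quadratic forms}. arXiv:2610.28001.

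\bibitem{DRS} W. Duke, Z. Rudnick and P. Sarnak, \emph{Density of integer points on affine homogeneous varieties}. Duke Math. J. 71 (1993), 143--179.

\bibitem{GW} R. Gangolli and G. Warner, \emph{Zeta functions of Selberg's type for some noncompact quotients of symmetric spaces of rank one}. Nagoya Math. J. 78 (1980), 1--44.

\bibitem{GN} A. Gorodnik and A. Nevo, \emph{Lifting, restricting and sifting integral points on affine homogeneous varieties}. Compos. Math. 148 (2012), 1695--1716.

\bibitem{HB} D. R. Heath-Brown, \emph{Sums and differences of three $k$th powers}. J. Number Theory 129 (2009), 1579--1594.

\bibitem{Huber} H. Huber, \emph{Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen}. Math. Ann. 138 (1959), 1--26.

\bibitem{KS} D. Kelmer and P. Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\PSL(2,\R)$}. J. Eur. Math. Soc. 11 (2009), 283--313.

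\bibitem{Kempf} G. Kempf, \emph{Instability in invariant theory}. Ann. of Math. 108 (1978), 299--316.

\bibitem{KM} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}. Ann. of Math. 148 (1998), 339--360.

\bibitem{Knieper} G. Knieper, \emph{The uniqueness of the maximal measure for geodesic flows on symmetric spaces of higher rank}. Israel J. Math. 149 (2005), 171--183.

\bibitem{LM} C. G. Latimer and C. C. MacDuffee, \emph{A correspondence between classes of ideals and classes of matrices}. Ann. of Math. 34 (1933), 313--316.

\bibitem{Margulis69} G. A. Margulis, \emph{Applications of ergodic theory to the investigation of manifolds of negative curvature}. Funct. Anal. Appl. 3 (1969), 335--336.

\bibitem{Margulis91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}. Springer, Berlin, 1991.

\bibitem{Rosenlicht} M. Rosenlicht, \emph{Toroidal algebraic groups}. Proc. Amer. Math. Soc. 12 (1961), 984--988.

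\bibitem{Sansuc} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}. J. Reine Angew. Math. 327 (1981), 12--80.

\bibitem{Sarnak} P. Sarnak, \emph{Class numbers of indefinite binary quadratic forms}. J. Number Theory 15 (1982), 229--247.

\end{thebibliography}

\end{document}
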